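\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}

\title[Anisotropic Lane--Emden equation]{A Liouville theorem for the anisotropic Lane--Emden equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B53; Secondary 35J92, 35J70, 35B33, 35B45}
\keywords{Anisotropic Lane--Emden equation, orthotropic operator, quasilinear H\'enon equation, Liouville theorem, Sobolev critical exponent}

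\begin{document}
\begin{abstract}
We show that the equation $-\sum_i\partial_i(|\partial_iu|^{p_i-2}\partial_iu)=u^q$, with arbitrary exponents $p_i>1$ and $q>\max_ip_i-1$, has a nonzero nonnegative weak solution in $\R^n$ if and only if $q+1$ is at least the anisotropic Sobolev exponent. Nothing is assumed about the solution at infinity. In the subcritical range we also obtain a universal pointwise bound in arbitrary open sets. A second application of the method is the optimal Liouville theorem for $-\Delta_pu=|x|^\alpha u^q$ with $\alpha\ge0$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}
We determine the exact range of the Liouville property for the anisotropic Lane--Emden equation
\begin{equation}\label{eq}
 -\sum_{i=1}^n\partial_i\bigl(|\partial_iu|^{p_i-2}\partial_iu\bigr)=u^q\quad\text{in }\R^n,\qquad p_i>1,\quad q>p_+-1,
\end{equation}
where $p_+=\max_ip_i$. The harmonic mean of the exponents and the Sobolev exponent are given by
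\[
 \frac1{\bar p}=\frac1n\sum_{i=1}^n\frac1{p_i},\qquad
 p^*=\begin{cases}\frac{n\bar p}{n-\bar p},&\bar p<n,\\[3pt]+\infty,&\bar p\ge n.\end{cases}
\]
By a weak solution we mean a distributional solution with $u\in L^{q+1}_{\rm loc}$ and $\partial_iu\in L^{p_i}_{\rm loc}$ for every $i$.

When all $p_i$ equal $2$, Gidas and Spruck \cite{GS} showed that zero is the only nonnegative solution for $q+1<p^*$. Serrin and Zou \cite{SZ} proved the corresponding theorem for the $p$-Laplacian. Pol\'a\v cik, Quittner and Souplet \cite{PQS} showed how such theorems yield universal estimates of singularities and decay. Recent work of Chen, Dai, Gui and Luo \cite{CDGL} and of Le \cite{Le1} treats Finsler $p$-Laplacians without a finite-energy condition. In all these results the operator has a single degree of homogeneity.

For unequal exponents, the Sobolev inequality is due to Troisi \cite{Tr}. Fragal\`a, Gazzola and Kawohl \cite{FGK} studied existence and Pohozaev-type nonexistence in bounded domains. El Hamidi and Rakotoson \cite{ER} constructed finite-energy solutions of \eqref{eq} for $q+1=p^*>p_+$. V\'etois \cite{Ve} described the decay of critical solutions and showed that, under strong anisotropy, their support is bounded in some directions. On the side of nonexistence, the test function method, applied to anisotropic inequalities by D'Ambrosio \cite{DA}, reaches
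\[
 q\le\frac{n(\bar p-1)}{n-\bar p}.
\]
To our knowledge, the gap between this exponent and $p^*-1$ has remained open for general nonnegative solutions. Since the equation has no radial reduction, existence for $q+1>p^*$ cannot be read off from an ordinary differential equation either.

A similar gap occurs for the quasilinear H\'enon equation
\begin{equation}\label{henon}
 -\Delta_pu=|x|^\alpha u^q\qquad\text{in }\R^n,\qquad 1<p<n,\quad\alpha\ge0.
\end{equation}
Here the expected condition is $q+1<\frac{p(n+\alpha)}{n-p}$. For $p=2$, Phan and Souplet \cite{PS} treated bounded solutions in dimension three, Guo and Wan \cite{GW} proved the general statement, and Dai and Qin \cite{DQ} gave a proof by scaling spheres. For general $p$ there is no Kelvin transform. Nonexistence of supersolutions is known for $q\le\frac{(n+\alpha)(p-1)}{n-p}$; see \cite{BP,MP}. We know of no proof in the full range when $p\ne2$ and $\alpha>0$.

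OpenAI \cite{OA} proved the H\'enon--Lane--Emden conjecture for systems by decomposing superlevel sets into intervals and comparing the Newton kernel on pairs of intervals. Results for fractional, polyharmonic and other potential systems followed \cite{MW,LLZ,Le2,HLZ}. Guo, Wang and Yuan \cite{GWY} used the interval comparison for the H\'enon parabolic equation. Their main step is a \emph{local pressure estimate}: for a nonnegative solution, the pressure term in the Pohozaev identity is bounded above by a small fraction of the local energy plus a controlled remainder. We take this principle, and the way it is turned into a universal energy bound, from \cite{OA,GWY}.

There are three obstacles to such an estimate for \eqref{eq}. The operator is nonlinear, so there is no kernel on which to compare intervals. It is not invariant under rotations, so long intervals cannot be discarded by averaging over directions as in \cite{GWY}. Finally, a localized Pohozaev identity contains the products
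\begin{equation}\label{mixed}
 |\partial_iu|^{p_i-1}|\partial_ju|,
\end{equation}
which the energy does not control when $p_i>p_j$.

Our main result settles both nonexistence and existence.

\begin{theorem}\label{main}
Let $n\ge2$, $p_1,\dots,p_n>1$, and $q>p_+-1$.
\begin{enumerate}
\item[(i)] If $q+1<p^*$, every nonnegative weak solution of \eqref{eq} is zero.
\item[(ii)] If $q+1\ge p^*$, then \eqref{eq} has a bounded nonzero nonnegative weak solution.
\end{enumerate}
\end{theorem}

Part (i) is the case $\Omega=\R^n$, $K=1$ of a local estimate, which allows a measurable coefficient with an explicit pinching condition.

\begin{theorem}\label{universal}
Let $n\ge2$, $q>p_+-1$, $\Gamma\ge1$, and $\Gamma(q+1)<p^*$. Let $\Omega\subset\R^n$ be open, and let $u\ge0$ be a weak solution of
\begin{equation}\label{eqK}
 -\sum_{i=1}^n\partial_i\bigl(|\partial_iu|^{p_i-2}\partial_iu\bigr)=K(x)u^q\quad\text{in }\Omega,\qquad1\le K\le\Gamma.
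\end{equation}
Then, for almost every $x\in\Omega$,
\[
 u(x)\le\frac{C}{\varrho(x)},\qquad \varrho(x)=\inf_{y\notin\Omega}\ \max_i|x_i-y_i|^{\frac{p_i}{q+1-p_i}}\in(0,\infty],
\]
where $C$ depends only on $n$, the $p_i$, $q$ and $\Gamma$.
\end{theorem}

The pressure estimate behind these theorems also holds for supercritical $q$. This allows us to treat \eqref{henon}.

\begin{theorem}\label{thmH}
Let $1<p<n$, $\alpha\ge0$, and $p<q+1<\frac{p(n+\alpha)}{n-p}$. Then every nonnegative weak solution $u\in C^1(\R^n)$ of \eqref{henon} is zero.
\end{theorem}

\begin{remark}
The upper bound in Theorem \ref{thmH} cannot be improved. At $q+1=\frac{p(n+\alpha)}{n-p}$, a constant multiple of
\[
 \bigl(1+|x|^{\frac{p+\alpha}{p-1}}\bigr)^{-\frac{n-p}{p+\alpha}}
\]
solves \eqref{henon}. The cases $\alpha=0$ and $p=2$ of Theorem \ref{thmH} are the results of \cite{SZ} and \cite{GW}. The standing condition $q>p_+-1$ says that \eqref{eq} is superlinear in every direction; we make no claim without it.
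\end{remark}

In the proof, the kernel comparison is replaced by a monotonicity property of
\[
 m(z,s,h)=\min_{|t-s|\le h}v(z,t),\qquad (z,s)\in\R^{n-1}\times\R.
\]
Passing from $v$ to $m$ shortens each interval of each superlevel set by $h$ at both ends. If $v$ is a supersolution, then $m$ is a supersolution in the variables $(z,s)$, and also in the variables $(z,h)$. Since $m$ is monotone in $h$, the second property forces the pressure to increase with $h$. The first property, together with a Lipschitz truncation, bounds the pressure at a suitable $h>0$. We apply this to solutions of Dirichlet problems in small cubes. No transversal cutoff is then needed, and the products \eqref{mixed} never occur. For \eqref{eq}, a weighted sum of the $n$ pressure estimates gives
\[
 \int_{(-\frac14,\frac14)^n}\Bigl(\sum_i|\partial_iu|^{p_i}+u^{q+1}\Bigr)\le C\Bigl[1+\int_{(-1,1)^n}\Bigl(\sum_i|\partial_iu|^{p_i}+u^{q+1}\Bigr)\Bigr]^{1-\eta}
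\]
with $\eta>0$, and scaling finishes the argument. No continuity of solutions of \eqref{eq} and no Harnack inequality is used.

Section \ref{s2} collects local bounds and facts about supersolutions. Section \ref{s3} contains the interval comparison and the pressure estimate. The three theorems are proved in Section \ref{s4}. The positive constants $C,c$ depend only on the parameters of the equation, unless stated otherwise.

\section{Preliminary estimates and infima of supersolutions}\label{s2}
Put $r=q+1>p_+$ and $Q=(-1,1)^n$. In Sections \ref{s2} and \ref{s3}, $L$ is either of the functions
\[
 L(\xi)=\sum_i\frac{|\xi_i|^{p_i}}{p_i},\qquad L(\xi)=\frac{|\xi|^p}{p},
\]
with $p_i=p$ for all $i$ in the second case. Both are convex and even in each $\xi_i$. Set
\[
 A=\nabla L,\qquad \LL u=-\diver A(\nabla u),\qquad \DD(\xi,\xi')=(A(\xi)-A(\xi'))\cdot(\xi-\xi').
\]
The function $L$ is comparable to $\sum_i|\xi_i|^{p_i}$, and
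\begin{gather}
 |A_i(\xi)|\le CL(\xi)^{1-\frac1{p_i}},\qquad L(\xi)\le A(\xi)\cdot\xi\le p_+L(\xi),\label{growth}\\
 L(\xi-\xi')\le\tau L(\xi)+C\tau^{-1}\DD(\xi,\xi')\qquad(0<\tau\le1).\label{mono}
\end{gather}
For $L=|\xi|^p/p$, inequality \eqref{mono} follows from the usual bound $\DD\ge c(|\xi|+|\xi-\xi'|)^{p-2}|\xi-\xi'|^2$, which gives $\DD\ge c\tau|\xi-\xi'|^p$ whenever $|\xi-\xi'|^p>\tau|\xi|^p$. In the other case, apply this to each coordinate.

For a bounded open box $P$, let $W_0(P)$ consist of the functions $w\in W^{1,1}(\R^n)$ which vanish outside $P$ and satisfy $\partial_iw\in L^{p_i}$. Dilation and mollification show that $C_c^\infty(P)$ is dense in $W_0(P)$, and that nonnegative elements have nonnegative approximations. For $0\le g\in L^\infty(P)$, minimization of $\int(L(\nabla v)-gv)$ gives a unique solution
\[
 v=S_Pg\in W_0(P),\qquad \LL v=g\ \text{ in }P,\qquad v\ge0.
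\]
If $w\ge0$ has finite energy near $\overline P$ and $\LL w\ge g$ in $P$, testing with $(v-w)_+$ gives $v\le w$. Taking $w=C_1-C_2|x_1|^{p_1/(p_1-1)}$, we see that $\|v\|_\infty$ is bounded in terms of $P$ and $\|g\|_\infty$.

Troisi's inequality \cite{Tr} states that $\|w\|_{p^*}\le C\prod_i\|\partial_iw\|_{p_i}^{1/n}$ for compactly supported $w$, whenever $p_i\ge1$ and $\bar p<n$. It implies
\begin{equation}\label{sob}
 \|w\|_\sigma\le C\Bigl(\int L(\nabla w)\Bigr)^{\frac1{\bar p}}\,|\{w\ne0\}|^{\frac1\sigma+\frac1n-\frac1{\bar p}}\qquad(1\le\sigma<p^*).
\end{equation}
Indeed, for $\sigma\ge\frac n{n-1}$ one applies it with exponents $\tilde p_i\in[1,p_i]$ whose Sobolev exponent is $\sigma$, and then uses H\"older's inequality. Smaller $\sigma$ follow by H\"older's inequality again.

The first lemma is De Giorgi's iteration in the two forms that we need.

\begin{lemma}\label{DG}
Let $0\le u\in L^r(Q)$, $\partial_iu\in L^{p_i}(Q)$, and $\LL u=g\ge0$ in $Q$.
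\begin{enumerate}
\item[(a)] If $r<p^*$, $g\le\Gamma u^q$, and $\int_Qu^r\le E$, then $u\le C(E)$ on $\frac12Q$.
\item[(b)] There is $c_0>0$, depending only on $n$ and $L$, such that if $u\le1$, $g\le2$, and $|\{u>\frac14\}|\le c_0$, then $u\le\frac12$ on $\frac12Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q^j=(\frac12+2^{-j-1})Q$, $k_j=k(2-2^{-j})$, and $Z_j=Q^j\cap\{u>k_{j+1}\}$. Take cutoffs $\chi_j$ supported in $Q^j$ and equal to one on $Q^{j+1}$, with $|\nabla\chi_j|\le C2^j$. Testing with $w_j=\chi_j^{p_+}(u-k_{j+1})_+$ and using \eqref{growth} gives
\[
 \int L(\nabla w_j)\le C2^{jp_+}\int_{Z_j}\Bigl(\sum_iu^{p_i}+gu\Bigr).
\]
In case (a), let $k\ge1$ and $Y_j=\int_{Q^j}(u-k_j)_+^r$. On $Z_j$ we have $k\le u\le2^{j+2}(u-k_j)$. Hence $\int L(\nabla w_j)\le C^{j+1}Y_j$ and $|Z_j|\le C^{j+1}k^{-r}Y_j$. By \eqref{sob} with $\sigma=r$,
\[
 Y_{j+1}\le C^{j+1}k^{-r^2(\frac1r+\frac1n-\frac1{\bar p})}Y_j^{1+\frac rn}.
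\]
The power of $k$ is negative and $Y_0\le E$. Thus $Y_j\to0$ if $k$ is large in terms of $E$.

In case (b), let $k=\frac14$ and $Y_j=\int_{Q^j}(u-k_j)_+$. Both $\int L(\nabla w_j)$ and $|Z_j|$ are at most $C^{j+1}Y_j$. Now \eqref{sob} with $\sigma=1$ gives $Y_{j+1}\le C^{j+1}Y_j^{1+1/n}$. Since $Y_0\le c_0$, we get $Y_j\to0$ for small $c_0$.
\end{proof}

From now until the end of Section \ref{s3}, write $x=(z,s)\in\R^{n-1}\times\R$ and $p=p_n$. The next lemma adapts standard arguments of nonlinear potential theory; compare \cite[Chapter 3]{HKM}.

\begin{lemma}\label{inf}
Let $P=\omega\times J$ be a bounded open box, and let $f(w)=w^q$ or $f(w)=0$. Let $w_1,w_2,\dots$ be bounded nonnegative functions on $\R^n$ with $\partial_iw_k\in L^{p_i}_{\rm loc}(\R^n)$ and $\LL w_k\ge f(w_k)$ in $P$. Then finite minima of the $w_k$ satisfy the same inequality.

Suppose also that $w_1=0$ for $z\notin\omega$, and put $w=\inf_kw_k$. Then $\partial_iw\in L^{p_i}_{\rm loc}(P)$ and $\LL w\ge f(w)$ in $P$. If $\chi=\chi(s)$ is Lipschitz, $0\le\chi\le1$, and $\chi w_1\in W_0(P)$, then $\chi^pw\in W_0(P)$ and
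\begin{equation}\label{cacc}
 \int_P\chi^pL(\nabla w)\le C\int_P\chi^pL(\nabla w_1)+C\int_P|\chi'|^pw_1^p.
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_c^\infty(P)$ and $\beta_\varepsilon=\min\{1,(w_2-w_1)_+/\varepsilon\}$. Test the inequality for $w_1$ with $\varphi\beta_\varepsilon$ and the one for $w_2$ with $\varphi(1-\beta_\varepsilon)$, and add. The terms containing $\nabla\beta_\varepsilon$ sum to
\[
 -\frac1\varepsilon\int_{\{0<w_2-w_1<\varepsilon\}}\varphi\,\DD(\nabla w_1,\nabla w_2)\le0.
\]
Dropping them and letting $\varepsilon\to0$ gives the inequality for $\min\{w_1,w_2\}$.

We may therefore assume that $w_k$ decreases to $w$. The function $\chi^p(w_1-w_k)$ is a nonnegative element of $W_0(P)$. Testing with it gives
\[
 \int_P\chi^pA(\nabla w_k)\cdot\nabla w_k\le\int_P\chi^pA(\nabla w_k)\cdot\nabla w_1+p\int_P\chi^{p-1}|\chi'||A_n(\nabla w_k)|\,w_1.
\]
By \eqref{growth} and Young's inequality, \eqref{cacc} holds for every $w_k$. Any Lipschitz cutoff $\chi$ with compact support in $J$ is allowed here. Weak compactness gives the asserted regularity of $w$, and lower semicontinuity gives \eqref{cacc}.

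To pass to the limit in the differential inequality, test with $\varphi(w+\varepsilon-w_k)_+$, which lies between $0$ and $\varepsilon\varphi$. Since $\partial_i\min\{w_k-w,\varepsilon\}\rightharpoonup0$ in $L^{p_i}_{\rm loc}(P)$, we obtain
\[
 \limsup_{k\to\infty}\int_{\{w_k<w+\varepsilon\}}\varphi\,\DD(\nabla w,\nabla w_k)\le C'\varepsilon,
\]
with $C'$ independent of $\varepsilon$. Also $|P\cap\{w_k\ge w+\varepsilon\}|\to0$. Hence $\DD(\nabla w,\nabla w_k)\to0$ locally in measure, and by \eqref{mono} so does $\nabla w_k-\nabla w$. The sequence $A_i(\nabla w_k)$ is locally bounded in $L^{p_i/(p_i-1)}$, so it converges to $A_i(\nabla w)$ in $L^1_{\rm loc}(P)$. This proves $\LL w\ge f(w)$.
\end{proof}

\section{Interval minima and a local pressure estimate}\label{s3}
Define the pressure in the $j$th direction by
\[
 \PP_j[u]=\partial_ju\,A_j(\nabla u)-L(\nabla u)+\frac{u^r}r.
\]
It is unchanged when the sign of $\partial_ju$ is reversed. For $0\le v\le u$, the mean value theorem gives
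\begin{equation}\label{lip}
 |\PP_j[u]-\PP_j[v]|\le C\sum_i\bigl(L(\nabla u)+L(\nabla v)\bigr)^{1-\frac1{p_i}}|\partial_i(u-v)|+u^q(u-v).
\end{equation}
This section is devoted to the following estimate, in which $r$ need not be subcritical.

\begin{proposition}\label{pressure}
Let $r>p_+$ and $\Gamma\ge1$. There are $C>0$ and $\eta\in(0,\frac1{p_+}-\frac1r]$ with the following property. Suppose that $u\ge0$ is bounded,
\[
 \LL u=g\ \text{ in }Q,\qquad u^q\le g\le\Gamma u^q,\qquad E=1+\int_Q\bigl(L(\nabla u)+u^r\bigr)<\infty.
\]
Then, for every $j$ and every Lipschitz function $\zeta\ge0$ which vanishes outside $\frac12Q$,
\begin{equation}\label{P}
 \int\zeta\,\PP_j[u]\le C\|\nabla\zeta\|_\infty E^{1-\eta}.
\end{equation}
The constants do not depend on $\|u\|_\infty$.
\end{proposition}

After relabeling the coordinates, we take $j=n$ and write $\PP=\PP_n$. We first study a function with zero boundary values. In the next two subsections, $P=\omega\times(-a,a)$ is a cube with $a\le1$, and
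\begin{equation}\label{setting}
 v=S_Pg,\qquad g\in L^\infty(P),\qquad g\ge v^q,\qquad \int_Pg^{r/q}\le E,\qquad E\ge1.
\end{equation}
In particular, $\int v^r\le E$ and $\int L(\nabla v)\le\int gv\le E$. We fix $0<d<a$ and a Lipschitz function $\chi=\chi(s)$ such that
\[
 0\le\chi\le1,\qquad|\chi'|\le d^{-1},\qquad\chi(s)=0\ \text{ for }|s|\ge a-d.
\]

\subsection{The interval comparison.} Choose the representative of $v$ which is absolutely continuous in $s$ for almost every $z$, and define
\[
 m_h(z,s)=m(z,s,h)=\min_{|t-s|\le h}v(z,t)\qquad(h>0).
\]
By continuity, such minima may be taken over countable dense sets of shifts.

\begin{lemma}\label{oneD}
For almost every $(z,s,h)$,
\begin{equation}\label{eik}
 -\partial_hm=|\partial_sm|.
\end{equation}
Moreover, at almost every point where $\partial_sm\ne0$, one of the two signs gives
\begin{equation}\label{end}
 m(z,s,h)=v(z,s\pm h),\qquad\partial_sm(z,s,h)=\partial_sv(z,s\pm h).
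\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ with $v(z,\cdot)\in W^{1,p}(\R)$. Moving one endpoint of an interval changes the minimum by at most the integral of $|\partial_sv|$ over the segment traversed. Thus $m(z,\cdot,\cdot)$ is continuous and belongs to $W^{1,p}_{\rm loc}$. It is locally constant on the open set where it is smaller than both endpoint values. Almost everywhere on $\{m=v(z,s\pm h)\}$, its gradient in $(s,h)$ equals that of $v(z,s\pm h)$. This gives \eqref{end} and $|\partial_hm|=|\partial_sm|$. Finally, $m$ is nonincreasing in $h$.
\end{proof}

For $0<h<d$, the function $m_h$ is an infimum of translates of $v$. Lemma \ref{inf}, with $w_1=v$, gives $\chi^pm_h\in W_0(P)$ and
\begin{equation}\label{mh}
 \LL m_h\ge m_h^q\ \text{ in }\omega\times\{|s|<a-h\},\qquad\int\chi^pL(\nabla m_h)\le Cd^{-p}E.
\end{equation}

\begin{lemma}\label{comp}
For almost every $h\in(0,d)$,
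\begin{equation}\label{compeq}
 \int\chi^p\,\PP[v]\le\int\chi^p\,\PP[m_h].
\end{equation}
\end{lemma}

\begin{proof}
Fix $|s|<a-d$ and put $M(z,h)=m(z,s,h)$. We regard $h$ as the $n$th space variable. If $0<h_1\le\frac d2$ and $h_1<h<2h_1$, then $[0,h]\subset[h-2h_1,h]\subset[-h,h]$. Therefore
\[
 M(z,h)=\min_{\pm}\ \inf_{0\le t\le2h_1}v\bigl(z,s\pm(h-t)\bigr).
\]
Since $L$ is even in $\xi_n$, each function on the right satisfies $\LL w\ge w^q$ in the variables $(z,h)\in\omega\times(h_1,2h_1)$, and it vanishes for $z\notin\omega$. The intervals $(h_1,2h_1)$ cover $(0,d)$. By Lemma \ref{inf},
\begin{equation}\label{Msuper}
 \LL M\ge M^q\quad\text{in }\omega\times(0,d),
\end{equation}
and $\partial_iM\in L^{p_i}(\R^{n-1}\times J)$ for every interval $J\Subset(0,d)$.

Let $0\le\psi\in C_c^\infty((0,d))$. For small $t>0$, set $M^t(z,h)=M(z,h-t\psi(h))$. As $M$ is nonincreasing in $h$, the difference $M^t-M$ is a nonnegative element of $W_0(\omega\times J)$ for some $J\Subset(0,d)$. Convexity and \eqref{Msuper} give
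\begin{equation}\label{var}
 \int\bigl(L(\nabla M^t)-L(\nabla M)\bigr)\ge\int A(\nabla M)\cdot\nabla(M^t-M)\ge\int M^q(M^t-M),
\end{equation}
where the integrals are over $\omega\times J$. In the variable $h'=h-t\psi(h)$,
\[
 \int L(\nabla M^t)=\int\frac{L\bigl(\nabla_zM(z,h'),(1-t\psi'(h))\partial_hM(z,h')\bigr)}{1-t\psi'(h)}\dd z\dd h'.
\]
Divide \eqref{var} by $t$ and let $t\to0$. On the left we use dominated convergence. On the right, $M$ is bounded and $(M^t-M)/t\to-\psi\,\partial_hM$ in $L^p$. We obtain
\[
 \int\psi'\bigl(L(\nabla M)-\partial_hM\,A_n(\nabla M)\bigr)\ge-\int\psi M^q\partial_hM=\int\psi'\,\frac{M^r}r.
\]
In other words, $\int\psi'\,\PP[M]\dd z\dd h\le0$.

By \eqref{eik} and Fubini's theorem, $\PP[M](z,h)=\PP[m_h](z,s)$ for almost every $(z,s,h)$ with $\chi(s)>0$. We multiply the last inequality by $\chi(s)^p$ and integrate in $s$, as \eqref{mh} permits. This gives
\[
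 \int_0^d\psi'(h)G(h)\dd h\le0,\qquad G(h)=\int\chi^p\,\PP[m_h].
\]
Hence $G$ agrees almost everywhere with a nondecreasing function.

It remains to find its limit at zero. As $h\to0$, we have $m_h\to v$ boundedly almost everywhere, and $\partial_i(\chi^p(v-m_h))\rightharpoonup0$ in $L^{p_i}$ by \eqref{mh}. Testing the inequality for $m_h$ with $\chi^p(v-m_h)\ge0$ gives
\[
 \int\chi^p\DD(\nabla v,\nabla m_h)\le\int\chi^pA(\nabla v)\cdot\nabla(v-m_h)+p\int\chi^{p-1}\chi'A_n(\nabla m_h)(v-m_h)\longrightarrow0.
\]
By \eqref{mono}, $\int\chi^pL(\nabla v-\nabla m_h)\to0$. Thus \eqref{lip} yields $G(h)\to\int\chi^p\,\PP[v]$, and \eqref{compeq} follows.
\end{proof}

\subsection{Estimates on long intervals.} The derivative $\partial_sm_h$ only sees endpoints of intervals of length at least $2h$. To show that these carry little energy, we first control the set where $v$ is much steeper than its height suggests. We use a one-dimensional, one-sided version of the Lipschitz truncation of Acerbi and Fusco \cite{AF}.

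\begin{lemma}\label{steep}
For $0<\varepsilon\le1$, let $Z_\varepsilon=\{x\in P:|\partial_sv|^p>(v/\varepsilon)^r\}$. Then
\[
 \int_{Z_\varepsilon}|\partial_sv|^p\le C\sqrt\varepsilon\,E.
\]
\end{lemma}

\begin{proof}
For $\Lambda>0$, set
\[
 w(z,s)=\inf_{t\in\R}\bigl(v(z,s+t)+\Lambda|t|\bigr).
\]
Then $0\le w\le v$ and $|\partial_sw|\le\Lambda$. Let $\mathcal M$ be the uncentered maximal function of $|\partial_sv|$ in the variable $s$. If $w<v$ at a point, some difference quotient of $v$ based there exceeds $\Lambda$ in modulus. Hence $\{w<v\}\subset\{\mathcal M>\Lambda\}$.

We claim that $w\in W_0(P)$ and $\LL w\ge0$ in $P$. Since $w\le\Lambda(a-|s|)_+$, it is the infimum of $v$ and the functions
\[
 w_{t,\nu}=\min\bigl\{v(z,s+t)+\Lambda|t|+\nu,\ \Lambda(a-|s|)_+\bigr\},\qquad t,\nu\in\mathbb Q,\quad\nu>0.
\]
In $P$, the second entry is a minimum of two affine functions, so it satisfies $\LL(\cdot)\ge0$. The first entry does so in $P\cap\{|s+t|<a\}$. In $P\cap\{|s+t|>a-\nu/\Lambda\}$, the minimum equals the second entry. These two open sets cover $P$, so $\LL w_{t,\nu}\ge0$ in $P$. Lemma \ref{inf}, with $w_1=v$ and the cutoff equal to one, proves the claim.

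For $k>0$, test the relations for $v$ and $w$ with $\min\{v-w,k\}$ and subtract:
\begin{equation}\label{trunc}
 \int_{\{v-w<k\}}\DD(\nabla v,\nabla w)\le k\int_{P\cap\{\mathcal M>\Lambda\}}g.
\end{equation}
Take $k=\varepsilon(4\Lambda)^{p/r}$. On $Z_\varepsilon\cap\{2\Lambda<|\partial_sv|\le4\Lambda\}$ we have $v<k$ and, by \eqref{mono},
\[
 |\partial_sv|^p\le2^p|\partial_s(v-w)|^p\le C\tau L(\nabla v)+C\tau^{-1}\DD(\nabla v,\nabla w).
\]
These sets form a partition of $Z_\varepsilon$ as $\Lambda$ runs over the integer powers of $2$. Summing \eqref{trunc} over these values gives
\[
 \int_{Z_\varepsilon}|\partial_sv|^p\le C\tau E+C\tau^{-1}\varepsilon\int_Pg\,\mathcal M^{p/r}.
\]
By H\"older's inequality and the Hardy--Littlewood theorem, the last integral is at most $E^{q/r}(\int\mathcal M^p)^{1/r}\le CE$. Choose $\tau=\sqrt\varepsilon$.
\end{proof}

\begin{lemma}\label{dirichlet}
Let $b=\frac1p-\frac1r$ and $\eta_0=\frac b{4rp}$. Under \eqref{setting},
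\[
 \int\chi^p\,\PP[v]\le Cd^{-p}E^{1-\eta_0}.
\]
\end{lemma}

\begin{proof}
Consider a point where \eqref{end} holds. Either $(z,s\pm h)\in Z_\varepsilon$, or
\[
 |\partial_sm_h|\le(m_h/\varepsilon)^{r/p}\le(v(z,s)/\varepsilon)^{r/p}.
\]
In the second case, \eqref{eik} gives $|\partial_sm_h|^p\le\varepsilon^{-r}v^{r-r/p}(-\partial_hm)$. Since $\int_0^d(-\partial_hm)\dd h\le v$ and $r+1-\frac rp=r(1-b)$, Lemma \ref{steep} yields
\[
 \frac1d\int_0^d\!\!\int|\partial_sm_h|^p\dd x\dd h\le2\int_{Z_\varepsilon}|\partial_sv|^p+\frac{\varepsilon^{-r}}d\int v^{r(1-b)}\le C\sqrt\varepsilon\,E+\frac{C\varepsilon^{-r}}dE^{1-b}.
\]
Take $\varepsilon=E^{-b/(2r)}$. We can then fix $h\in(0,d)$ for which \eqref{compeq} holds and
\begin{equation}\label{flat}
 \|\partial_sm_h\|_p\le Cd^{-1}E^{\frac1p-\eta_0}.
\end{equation}

Test the inequality in \eqref{mh} with $\chi^pm_h$. Because $A(\xi)\cdot\xi\le rL(\xi)$,
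\[
 \int\chi^p\Bigl(\frac{m_h^r}r-L(\nabla m_h)\Bigr)\le\frac Cd\int\chi^{p-1}|A_n(\nabla m_h)|\,m_h.
\]
Consequently, by \eqref{growth} and H\"older's inequality,
\[
 \int\chi^p\,\PP[m_h]\le C\Bigl(\int\chi^pL(\nabla m_h)\Bigr)^{1-\frac1p}\Bigl(\|\partial_sm_h\|_p+\frac{\|v\|_p}d\Bigr).
\]
Here $\|v\|_p\le CE^{1/r}=CE^{\frac1p-b}$. The assertion follows from \eqref{mh}, \eqref{flat} and \eqref{compeq}.
\end{proof}

\subsection{Localization and proof of Proposition \ref{pressure}.} We now replace $u$ by a function which vanishes on the walls of a fine grid.

\begin{proof}[Proof of Proposition \ref{pressure}]
Assume $\|\nabla\zeta\|_\infty=1$. Fix $\gamma>0$ such that
\begin{equation}\label{gamma}
 3\gamma\le\frac1{p_+}-\frac1r,\qquad(n+2p)\gamma\le\frac{\eta_0}2,
\end{equation}
and put $\ell=\frac18E^{-\gamma}$, $d=\ell^2$. Consider a grid of cubes of side $\ell$, and let $\Sigma$ be the set of points within distance $2d$ of its walls. This set has density at most $4n\ell$. By averaging over translations of the grid, we may arrange that
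\begin{equation}\label{walls}
 \int_{\Sigma\cap Q}\bigl(L(\nabla u)+u^r\bigr)\le4n\ell E.
\end{equation}
Let $U\Subset Q$ be the union of the open grid cubes $P$ which meet $\frac12Q$. On each of them, put $v=S_Pg$. Comparison gives $0\le v\le u$, and hence $g\ge v^q$. Thus \eqref{setting} holds in every cube, with $CE$ in place of $E$. Also $\int_UL(\nabla v)\le\int_Ugv\le CE$.

We show that $v$ is close to $u$; all norms are taken over $U$. Let $\phi$ be the minimum of $1$ and $d^{-1}$ times the distance to the walls. Write
\[
 u-v=\varphi+(1-\phi)u,\qquad\varphi=\phi u-v.
\]
The restriction of $\varphi$ to each cube belongs to $W_0(P)$. By \eqref{walls} and \eqref{gamma},
\begin{equation}\label{layer}
 \|\partial_i((1-\phi)u)\|_{p_i}\le C(\ell E)^{\frac1{p_i}}+C\ell^{-2}E^{\frac1r}\le C(\ell E)^{\frac1{p_i}}.
\end{equation}
Testing the equations for $u$ and $v$ with $\varphi$ and subtracting, we find
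\[
 \int_U\DD(\nabla u,\nabla v)=\int_U\bigl(A(\nabla u)-A(\nabla v)\bigr)\cdot\nabla((1-\phi)u)\le C\ell^{1/p_+}E.
\]
Apply \eqref{mono} with $\tau=\ell^{1/(2p_+)}$, and set $\beta=1/(2p_+^2)$. Together with \eqref{layer}, this gives
\[
 \|\partial_i(u-v)\|_{p_i}+\|\partial_i\varphi\|_{p_i}\le C\ell^\beta E^{\frac1{p_i}}.
\]
The equation for $v$ and \eqref{walls} then give
\[
 \int_Uu^q(u-v)\le\int_Ug(u-v)=\int_UA(\nabla v)\cdot\nabla\varphi+\int_Ug(1-\phi)u\le C\ell^\beta E.
\]
By \eqref{lip}, we conclude that
\begin{equation}\label{close}
 \int_U|\PP[u]-\PP[v]|\le C\ell^\beta E.
\end{equation}

In each cube, let $\chi_P(s)$ vanish within distance $d$ of the two faces orthogonal to the $s$-axis, equal one at distance at least $2d$ from them, and be affine in between. Put
\[
 \tilde\zeta=\sum_{P\subset U}\bigl(\inf_P\zeta\bigr)\chi_P^p\mathbf 1_P.
\]
Then $0\le\tilde\zeta\le C$ and $|\zeta-\tilde\zeta|\le C\ell+C\mathbf1_\Sigma$. There are at most $C\ell^{-n}$ cubes. Using \eqref{walls}, \eqref{close}, and Lemma \ref{dirichlet} in each cube, we obtain
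\[
 \int\zeta\,\PP[u]\le\int\tilde\zeta\,\PP[v]+C\ell^\beta E\le C\ell^{-n-2p}E^{1-\eta_0}+C\ell^\beta E.
\]
By \eqref{gamma}, this proves \eqref{P} with $\eta=\min\{\eta_0/2,\beta\gamma\}$. Finally, take the smallest of the exponents obtained for the $n$ directions.
\end{proof}

\section{Uniform energy bounds and proofs of the theorems}\label{s4}
Except in the proof of Theorem \ref{thmH}, we now take $L(\xi)=\sum_i|\xi_i|^{p_i}/p_i$. Set
\[
 \kappa_i=\frac r{p_i}-1>0,\qquad\delta=r-\sum_i\kappa_i,\qquad Q_\lambda(x)=x+\prod_i(-\lambda^{\kappa_i},\lambda^{\kappa_i}).
\]
Then $\delta>0$ exactly when $r<p^*$. We write $2Q_\lambda(x)$ for the concentric box with doubled sides. The rescaling
\begin{equation}\label{scale}
 u_{x,\lambda}(y)=\lambda\,u(x_1+\lambda^{\kappa_1}y_1,\dots,x_n+\lambda^{\kappa_n}y_n)
\end{equation}
multiplies $\LL u$ by $\lambda^q$. It therefore preserves the class of equations \eqref{eqK}, and
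\[
 \mathcal E(x,\lambda):=\lambda^\delta\int_{Q_\lambda(x)}\bigl(L(\nabla u)+u^r\bigr)=\int_Q\bigl(L(\nabla u_{x,\lambda})+u_{x,\lambda}^r\bigr).
\]

\begin{proposition}\label{energy}
Under the assumptions of Theorem \ref{universal}, $\mathcal E(x,\lambda)\le C$ whenever $2Q_\lambda(x)\Subset\Omega$.
\end{proposition}

\begin{proof}
By Lemma \ref{DG}(a) and \eqref{scale}, $u$ is locally bounded. Suppose first that $Q\Subset\Omega$, and let $E=1+\mathcal E(0,1)$. Fix a cutoff $\zeta\ge0$ supported in $\frac12Q$ and equal to one on $\frac14Q$. Put
\[
 e_i=\int\zeta|\partial_iu|^{p_i},\qquad b_i=\frac1{p_i}-\frac1{\Gamma r}>0.
\]
Testing the equation with $\zeta u$ gives
\begin{equation}\label{test}
 \Bigl|\sum_ie_i-\int\zeta Ku^r\Bigr|\le C\sum_iE^{1-\frac1{p_i}+\frac1r}\le CE^{1-\eta}.
\end{equation}
Since $K\le\Gamma$, Proposition \ref{pressure} and \eqref{test} imply
\[
 e_j\le\sum_i\frac{e_i}{p_i}-\frac1r\int\zeta u^r+CE^{1-\eta}\le\sum_ib_ie_i+CE^{1-\eta}\qquad(1\le j\le n).
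\]
Multiply by $b_j$ and sum:
\[
 \Bigl(1-\sum_jb_j\Bigr)\sum_ib_ie_i\le CE^{1-\eta}.
\]
The condition $\Gamma r<p^*$ says precisely that $\sum_jb_j<1$. Thus every $e_i$ is at most $CE^{1-\eta}$, and by \eqref{test} so is $\int\zeta u^r$. Fix $\theta\in(0,1)$ with $Q_\theta(0)\subset\frac14Q$. After rescaling, we have proved
\begin{equation}\label{gain}
 \mathcal E(x,\theta\lambda)\le C\bigl(1+\mathcal E(x,\lambda)\bigr)^{1-\eta}\qquad\text{if }Q_\lambda(x)\Subset\Omega.
\end{equation}

Let $\Omega'\Subset\Omega$ be open. Call $(x,\lambda)$ admissible if $2Q_\lambda(x)\subset\Omega'$, and let $\mathcal S$ be the supremum of $\mathcal E$ over admissible pairs. It is finite, because $\delta>0$ and the energy on $\Omega'$ is finite. An admissible box $Q_\lambda(x)$ is covered by a bounded number of boxes $Q_{\theta^2\lambda}(y)$ with $y\in Q_\lambda(x)$, and each pair $(y,\theta\lambda)$ is admissible. Applying \eqref{gain} to these pairs gives
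\[
 \mathcal S\le C(1+\mathcal S)^{1-\eta}.
\]
Hence $\mathcal S\le C$, independently of $\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal} and Theorem \ref{main}(i)]
Let $x$ be a Lebesgue point of $u$, and let $0<\lambda<\theta\varrho(x)$. Then $2Q_\lambda(x)\Subset\Omega$. Proposition \ref{energy} and Lemma \ref{DG}(a) give $u_{x,\lambda}\le C$ on $\frac12Q$, so $u(x)\le C/\lambda$. Let $\lambda\to\theta\varrho(x)$. If $\Omega=\R^n$, then $\varrho=\infty$ and $u=0$.
\end{proof}

For existence we use a principle familiar from shooting methods, see \cite{LV}: nonexistence for the Dirichlet problem should produce an entire solution. Here the shooting is replaced by a fixed point argument in large cubes.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
For small $t\in(0,1)$, put $\tilde q=q+t$, so that $\tilde q+1>p^*$. The function
\[
 \Phi_t(x)=3-\sum_i\frac{p_i-1}{p_i}\Bigl(\frac tn\Bigr)^{\frac1{p_i-1}}|x_i|^{\frac{p_i}{p_i-1}}
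\]
satisfies $\LL\Phi_t=t$ in $\R^n$ and $\Phi_t\ge2$ on $Q$. Choose a cube $P$, centered at the origin, which contains $t^{-1}Q$ and $\{\Phi_t>0\}$. With $c_0$ from Lemma \ref{DG}(b), set
\[
 k=1+\sum_i\frac{q+2}{p_i},\qquad M_0=\max\{1,4^k/c_0\}.
\]

Call a function on $P$ symmetric if it is even in each $x_i$ and nonincreasing in each $|x_i|$. The operator $S_P$ preserves this property. Indeed, let $v=S_Pg$ with $g$ symmetric. Evenness follows from uniqueness. Let $\hat v$ and $\hat g$ be the reflections in a hyperplane $\{x_i=c\}$ with $c>0$. On $P\cap\{x_i>c\}$ we have $\hat g\ge g$, and testing there with $(v-\hat v)_+$ gives $v\le\hat v$. This is the required monotonicity.

Let $\mathcal C\subset L^1(P)$ be the closed convex set of symmetric functions $w$ with $0\le w\le\|S_P(M_0^{\tilde q}+1)\|_\infty$. Let $\Pi$ be the nearest-point projection of $\R$ onto $[0,1+t]$. Define a map of $\mathcal C\times[0,1+t]$ into itself by
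\[
 (w,\tau)\longmapsto\Bigl(S_P\bigl[\min\{\tau,1\}\min\{w,M_0\}^{\tilde q}+(\tau-1)_+\bigr],\ \Pi\Bigl(\tau+1-\int_Qw^k\Bigr)\Bigr).
\]
Its first component is bounded in $W_0(P)$, so its range is relatively compact. It is continuous by \eqref{mono} and the identity $\int\DD(\nabla v,\nabla v')=\int(g-g')(v-v')$ for $v=S_Pg$, $v'=S_Pg'$. Schauder's theorem gives a fixed point $(u,\tau)$. If $\tau=0$, then $u=0$ and the second component equals $1$. If $\tau=1+t$, comparison gives $u\ge\Phi_t$, and the second component is less than $1+t$. Both are impossible, so
\begin{equation}\label{norm}
 0<\tau<1+t,\qquad\int_Qu^k=1.
\end{equation}

We claim that $M=\|u\|_\infty\le M_0$. We may assume $M\ge1$. Apply \eqref{scale} at the origin, with $\lambda=1/M$ and the exponents $\tilde\kappa_i$ corresponding to $\tilde q$. The rescaled function is at most $1$, and its right-hand side is at most $2$. By symmetry, its essential supremum on $\frac12Q$ is $1$. Lemma \ref{DG}(b) shows that it exceeds $\frac14$ on a subset of $Q$ of measure at least $c_0$. Scaling back, we get
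\[
 1=\int_Qu^k\ge c_04^{-k}M^{k-\sum_i\tilde\kappa_i}\ge c_04^{-k}M,
\]
which proves the claim.

Next suppose that $\tau\le1$, so that $\LL u=\tau u^{\tilde q}$ in $P$. We use a Pohozaev inequality, in the spirit of \cite{FGK}. Put $e_i=\int|\partial_iu|^{p_i}$ and $b_i=\frac1{p_i}-\frac1{\tilde q+1}>0$. For $\varepsilon>0$, let $u^\varepsilon\in W_0(P)$ be obtained from $u$ by replacing $x_j$ with $(1+\varepsilon)x_j$. Convexity gives
\[
 \int\bigl(L(\nabla u^\varepsilon)-L(\nabla u)\bigr)\ge\tau\int u^{\tilde q}(u^\varepsilon-u).
\]
Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we find
\[
 e_j-\sum_i\frac{e_i}{p_i}\ge-\frac\tau{\tilde q+1}\int u^{\tilde q+1}=-\frac1{\tilde q+1}\sum_ie_i.
\]
Thus $e_j\ge\sum_ib_ie_i>0$ for every $j$. Multiplying by $b_j$ and summing gives $\sum_jb_j\le1$, contrary to $\tilde q+1>p^*$. Hence $\tau>1$.

For each small $t$ we have found a function $u^{(t)}$ which satisfies \eqref{norm} and
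\[
 0\le u^{(t)}\le M_0,\qquad0\le\LL u^{(t)}-(u^{(t)})^{q+t}\le t\quad\text{in }t^{-1}Q.
\]
Let $\chi\in C_c^\infty(\R^n)$ be a nonnegative cutoff. Testing with $\chi^{p_+}u^{(t)}$ gives local energy bounds that are uniform in $t$. Along a sequence $t\to0$, we therefore have $u^{(t)}\to u$ almost everywhere and $\partial_iu^{(t)}\rightharpoonup\partial_iu$ in $L^{p_i}_{\rm loc}$. Testing with $\chi(u^{(t)}-u)$ gives $\int\chi\,\DD(\nabla u,\nabla u^{(t)})\to0$, so the derivatives converge strongly by \eqref{mono}. The limit is a bounded nonnegative solution of \eqref{eq} with $\int_Qu^k=1$.
\end{proof}

For \eqref{henon}, the exponent may be supercritical away from the origin. As in \cite{GWY}, we estimate the radial pressure and insert the result in a Pohozaev identity.

\begin{proof}[Proof of Theorem \ref{thmH}]
Now $L(\xi)=|\xi|^p/p$. Write $K=|x|^\alpha$ and
\[
 E(t)=1+\int_{B_t}\bigl(|\nabla u|^p+Ku^r\bigr).
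\]
Let $1\le t<t'\le2$ and $d=t'-t$. Choose a smooth radial nonincreasing function $\varphi$, equal to one on $B_t$ and to zero outside $B_{t+d/2}$, such that $w=-x\cdot\nabla\varphi\ge0$ satisfies $\|w\|_{C^1}\le Cd^{-2}$.

By \cite{DMS}, if $L$ is $C^1$ and strictly convex and $g$ is continuous, every $C^1$ weak solution of $\LL u=g$ satisfies
\[
 \int\Bigl(\sum_{i,j}A_i(\nabla u)\,\partial_ju\,\partial_iX_j-L(\nabla u)\diver X\Bigr)=\int g\,X\cdot\nabla u\qquad(X\in C_c^1(\R^n;\R^n)).
\]
Take $X=\varphi x$ and integrate by parts on the right. With $e=x/|x|$, this gives
\begin{equation}\label{poho}
\begin{gathered}
 \int\varphi\Bigl(\frac{n+\alpha}rKu^r-\frac{n-p}p|\nabla u|^p\Bigr)=\int w\,\PP_{\rm rad},\\
 \PP_{\rm rad}=|\nabla u|^{p-2}(e\cdot\nabla u)^2-\frac{|\nabla u|^p}p+\frac{Ku^r}r.
\end{gathered}
\end{equation}

Let $0<\ell\le cd$, with $c$ small. Take a maximal $\frac\ell4$-separated set $\{y_k\}$ in $\supp w$. Choose a nonnegative partition of unity $\{\zeta_k\}$ on $\supp w$, with $\supp\zeta_k\subset B_{\ell/2}(y_k)$ and $|\nabla\zeta_k|\le C/\ell$. Let $O_k$ be an orthogonal map which sends the last basis vector to $y_k/|y_k|$, and put
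\[
 P_k=y_k+\ell O_kQ,\qquad K_k=\inf_{P_k}K,\qquad\mu_k=(K_k\ell^p)^{\frac1{r-p}}.
\]
These cubes lie in $B_{t'}\setminus B_{1/2}$ and have bounded overlap, and there are at most $C\ell^{-n}$ of them. On $P_k$,
\begin{equation}\label{freeze}
 1\le K/K_k\le1+C\ell\le2,\qquad\bigl|e-y_k/|y_k|\bigr|\le C\ell.
\end{equation}
The function $\tilde u(y)=\mu_ku(y_k+\ell O_ky)$ solves $-\Delta_p\tilde u=(K/K_k)\tilde u^q$ in $Q$. Under this rescaling, the integrals of $|\nabla u|^p$ and of $K_ku^r$ are both multiplied by $\mu_k^p\ell^{p-n}$, which is comparable to a fixed power of $\ell$. The rescaled weight $w\zeta_k$ has Lipschitz constant at most $Cd^{-2}$.

Apply Proposition \ref{pressure} to $\tilde u$ with $\Gamma=2$, and use the inequality $Y^{1-\eta}\le\ell Y+\ell^{-1/\eta}$ for $Y\ge0$. After scaling back and using \eqref{freeze}, we obtain
\[
 \int w\zeta_k\,\PP_{\rm rad}\le Cd^{-2}\Bigl(\ell\int_{P_k}\bigl(|\nabla u|^p+Ku^r\bigr)+\ell^{-N}\Bigr),
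\]
where $N=N(n,p,q)\ge1/\eta$. Summing over $k$ and increasing $N$ gives
\begin{equation}\label{rad}
 \int w\,\PP_{\rm rad}\le Cd^{-2}\bigl(\ell E(t')+\ell^{-N}\bigr).
\end{equation}
Since $K\ge1$ on $\supp\nabla\varphi$, testing \eqref{henon} with $\varphi u$ gives
\[
 \Bigl|\int\varphi\bigl(|\nabla u|^p-Ku^r\bigr)\Bigr|\le Cd^{-2}E(t')^{1-\frac1p+\frac1r}\le Cd^{-2}\bigl(\ell E(t')+\ell^{-N}\bigr).
\]
The hypothesis on $q$ means that $\frac{n+\alpha}r>\frac{n-p}p$. The last estimate, \eqref{poho} and \eqref{rad} therefore imply
\[
 E(t)\le Cd^{-2}\bigl(\ell E(t')+\ell^{-N}\bigr).
\]
Put $N'=2N+2$ and $\vartheta=2^{-N'-1}$, and choose $\ell=c\vartheta d^2$ with $c$ small. Then
\[
 E(t)\le\vartheta E(t')+C(t'-t)^{-N'}.
\]
We iterate this along $t_j=2-2^{-j}$. Since $E(2)<\infty$ and $\vartheta2^{N'}=\frac12$, we get $E(1)\le C$, with $C$ independent of $u$.

For $R>0$ and $\kappa=\frac{p+\alpha}{r-p}$, the function $R^\kappa u(Rx)$ also solves \eqref{henon}. Hence
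\[
 \int_{B_R}|x|^\alpha u^r\le CR^{\,n+\alpha-\kappa r}.
\]
The exponent is negative because $r<\frac{p(n+\alpha)}{n-p}$. Letting $R\to\infty$ gives $u=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984), 125--145.
\bibitem{BP} M.-F. Bidaut-V\'eron and S. Pohozaev, \emph{Nonexistence results and estimates for some nonlinear elliptic problems}, J. Anal. Math. 84 (2001), 1--49.
\bibitem{CDGL} L. Chen, W. Dai, C. Gui and Y. Luo, \emph{Liouville theorems for $p$-Laplacian equations in convex cones without finite-energy condition}, arXiv:2605.29281.
\bibitem{DQ} W. Dai and G. Qin, \emph{Liouville-type theorems for fractional and higher-order H\'enon--Hardy type equations via the method of scaling spheres}, Int. Math. Res. Not. (2023), 9001--9070.
\bibitem{DA} L. D'Ambrosio, \emph{Liouville theorems for anisotropic quasilinear inequalities}, Nonlinear Anal. 70 (2009), 2855--2869.
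\bibitem{DMS} M. Degiovanni, A. Musesti and M. Squassina, \emph{On the regularity of solutions in the Pucci--Serrin identity}, Calc. Var. Partial Differential Equations 18 (2003), 317--334.
\bibitem{ER} A. El Hamidi and J. M. Rakotoson, \emph{Extremal functions for the anisotropic Sobolev inequalities}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 741--756.
\bibitem{FGK} I. Fragal\`a, F. Gazzola and B. Kawohl, \emph{Existence and nonexistence results for anisotropic quasilinear elliptic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 715--734.
\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.
\bibitem{GWY} Y. Guo, W. Wang and T. Yuan, \emph{A Liouville theorem for the H\'enon parabolic equation}, arXiv:2611.22568.
\bibitem{GW} Z. Guo and F. Wan, \emph{Further study of a weighted elliptic equation}, Sci. China Math. 60 (2017), 2391--2406.
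\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.
\bibitem{HLZ} H. Hu, Z. Long and W. Zou, \emph{Weighted potential and Green systems with Dini coefficients and primitive growth}, arXiv:2610.26656.
\bibitem{Le1} P. Le, \emph{Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality}, arXiv:2610.00337.
\bibitem{Le2} P. Le, \emph{The polyharmonic H\'enon--Lane--Emden conjecture}, arXiv:2611.02448.
\bibitem{LV} C. Li and J. Villavert, \emph{A degree theory framework for semilinear elliptic systems}, Proc. Amer. Math. Soc. 144 (2016), 3731--3740.
\bibitem{LLZ} K. Li, H. Lu and Z. Zhang, \emph{The fractional H\'enon--Lane--Emden conjecture and some critical nonexistence phenomena}, arXiv:2610.22802.
\bibitem{MW} L. Mei and J. Wei, \emph{A proof of the fractional Lane--Emden conjecture}, arXiv:2610.10188.
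\bibitem{MP} E. Mitidieri and S. I. Pohozaev, \emph{A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. 234 (2001), 1--362.
\bibitem{OA} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, 24 September 2026, \url{https://github.com/openai/math}.
\bibitem{PS} Q. H. Phan and Ph. Souplet, \emph{Liouville-type theorems and bounds of solutions of Hardy--H\'enon equations}, J. Differential Equations 252 (2012), 2544--2562.
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. I. Elliptic equations and systems}, Duke Math. J. 139 (2007), 555--579.
\bibitem{SZ} J. Serrin and H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. 189 (2002), 79--142.
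\bibitem{Tr} M. Troisi, \emph{Teoremi di inclusione per spazi di Sobolev non isotropi}, Ricerche Mat. 18 (1969), 3--24.
\bibitem{Ve} J. V\'etois, \emph{Decay estimates and a vanishing phenomenon for the solutions of critical anisotropic equations}, Adv. Math. 284 (2015), 122--158.
\end{thebibliography}
\end{document}
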